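\documentclass[reqno,oneside,12pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\usepackage[left=3cm,right=3cm]{geometry}

\newcommand{\C}{\mathbf{C}}
\newcommand{\R}{\mathbf{R}}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\A}{\mathbf{A}}
\newcommand{\G}{\mathbb{G}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\Qbar}{\overline{\Q}}
\renewcommand{\Re}{\operatorname{Re}}
\DeclareMathOperator{\Per}{Per}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\rk}{rk}
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemme}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
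\newtheorem{bigthm}{Theorem}
\renewcommand{\thebigthm}{\Alph{bigthm}}
\newtheorem{bigcor}[bigthm]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{rmq}[thm]{Remark}

\begin{document}
\title[Manin--Mumford for the automorphism group of Markov surfaces]{A Manin--Mumford theorem for the full automorphism group of Markov surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine the subvarieties of a product of Markov surfaces that contain a Zariski dense set of points fixed by loxodromic automorphisms. The automorphisms may change with the point, provided that their axes meet a fixed compact set. These subvarieties come from torsion cosets of an algebraic torus, through the eigenvalues of simple closed curves. The result holds in every dimension and for all complex parameters other than the Picard parameter. The proof combines canonical heights attached to arbitrary real slopes with a transcendence theory for B\"ottcher coordinates.
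\end{abstract}

\tableofcontents

\section{Introduction}

For $D\in\C$, let $\cM_D\subset\C^3$ be the Markov surface
\begin{equation}
x^2+y^2+z^2=xyz+D .
\end{equation}
Its points are $\SL_2(\C)$-characters of the once punctured torus. Each simple closed curve, that is each primitive vector $\pm m\in\Z^2$, has a trace function $x_m=t_m+t_m^{-1}$ on $\cM_D$. The group $\Aut(\cM_D)$ is an extension of $\PGL_2(\Z)$ by a group of order $4$. An automorphism is \emph{loxodromic} if its matrix has spectral radius $>1$. It then has an \emph{axis}, the geodesic of the hyperbolic plane $\HH^2$ that joins its two eigenlines.

Unlikely intersection problems on $\cM_D$ have so far concerned the periodic points of one or two given loxodromic automorphisms. Here we consider all of them at once. For a compact set $K\subset\HH^2$, put
\begin{equation}
\Per_K(D)=\bigcup\ \{\Per(f): f\in\Aut(\cM_D)\text{ is loxodromic and its axis meets }K\}.
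\end{equation}
If $K$ is large enough, every loxodromic automorphism is conjugate to one whose axis meets $K$, in the same way as every indefinite binary quadratic form is equivalent to a reduced one. For instance, $\Per_K(0)$ then contains a suitably marked fibre group of every hyperbolic once punctured torus bundle. These points play the role of the CM points in the Andr\'e--Oort problem.

\subsection{Unlikely intersections for the whole automorphism group}
Consider a product $\cM_{D_1}\times\dots\times\cM_{D_n}$. Choose two distinct simple closed curves $a_i,b_i$ for each factor, and let
\[
\tau=(x_{a_i},x_{b_i})_{i}:\prod_i\cM_{D_i}\to\A^{2n},\qquad \pi:\G_m^{2n}\to\A^{2n},\quad (t_j)\mapsto(t_j+t_j^{-1}).
\]
Both maps are finite. A subvariety is \emph{toric} if, for some choice of the curves, it is an irreducible component of $\tau^{-1}(\pi(H))$, where $H$ is a torsion coset on which no coordinate is identically $\pm1$. It is \emph{special} if, after reordering the factors, it has the form $\{q\}\times V'$, where $V'$ is toric and each coordinate of $q$ is fixed by a loxodromic automorphism. Either of the two factors may be absent.

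\begin{bigthm}\label{thm:A}
Let $D_1,\dots,D_n\in\C\setminus\{4\}$ and let $V\subset\cM_{D_1}\times\dots\times\cM_{D_n}$ be an irreducible closed subvariety. The following are equivalent.
\begin{enumerate}
\item For some compact $K\subset\HH^2$, the set $V\cap\prod_i\Per_K(D_i)$ is Zariski dense in $V$.
\item $V$ is special.
\end{enumerate}
\end{bigthm}

For $n=1$ this reads as follows. An irreducible curve in $\cM_D$ meets some $\Per_K(D)$ in an infinite set if and only if, along the curve, two distinct simple closed curves satisfy a relation $t_a^k=t_b^l$ with $(k,l)\neq(0,0)$, and neither has trace identically $\pm2$. So a curve without such a relation contains only finitely many suitably marked characters of punctured torus bundles, all monodromies taken together. The compact set $K$ cannot be omitted (Remark \ref{rmq:K}). We do not classify the subvarieties that appear without it, and our proof is not effective.

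\subsection{Fixed automorphisms}
When the automorphisms do not vary, the proof gives the dynamical Manin--Mumford theorem in every dimension.

\begin{bigthm}\label{thm:B}
Let $f_i\in\Aut(\cM_{D_i})$ be loxodromic, with $D_i\neq4$, and let $V\subset\prod_i\cM_{D_i}$ be irreducible, with a Zariski dense set of periodic points of $f_1\times\dots\times f_n$. Then $V$ is a product, over the blocks $I$ of a partition of $\{1,\dots,n\}$, of varieties $\{(\gamma_ip)_{i\in I}:p\in Y\}$ such that:
\begin{enumerate}
\item the $D_i$, $i\in I$, have a common value $D$, the $\gamma_i$ lie in $\Aut(\cM_D)$, and the maps $\gamma_i^{-1}f_i\gamma_i$ have a common iterate $f$;
\item $Y$ is a periodic point of $f$, or $\cM_D$, or a curve fixed pointwise by an involution that conjugates an iterate of $f$ to its inverse.
\end{enumerate}
\end{bigthm}

Iterates may be negative. The diagonal of $\cM_D\times\cM_D$ gives the following.

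\begin{bigcor}\label{cor:C}
Let $D\neq4$. Two loxodromic automorphisms of $\cM_D$ have a Zariski dense set of common periodic points if and only if they have a common iterate. On every such surface, there are two loxodromic automorphisms with infinitely many common periodic points and no common iterate.
\end{bigcor}

The first assertion was conjectured by Abboud \cite{Ab1}. He proved it for $D=0$ and $D=2-2\cos(\pi/q)$, using hyperbolic geometry, and for transcendental $D$ in \cite{Ab1,Ab2}. The second assertion shows that the expectation recorded in \cite[\S1.1]{Ab1}, that an infinite intersection should suffice, fails on these surfaces. Dujardin and Favre \cite{DF} conjectured the analogue of the case $n=1$ of Theorem \ref{thm:B} for H\'enon maps, and Gauthier and Zhang \cite{GZ} recently proved it. For split maps of $(\mathbf P^1)^n$, see Ghioca, Nguyen and Ye \cite{GNY}. In all these results the maps are fixed in advance.

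\subsection{Green functions and arithmetic equidistribution}
As the automorphism varies, its eigenlines accumulate on arbitrary real slopes, which in general are fixed by no automorphism. We therefore attach a Green function $G_\xi$ and a height $h_\xi$ to every $\xi\in\R^2$. For eigenvectors of a loxodromic map these are, up to scaling, the objects of \cite{Ab1}. Filip and Tosatti \cite{FT} constructed a similar family on K3 surfaces. We apply the equidistribution theorem of Yuan and Zhang \cite{YZ} to Euclidean norms of several $G_\xi$. This forces linear relations between the $G_\xi$.

The heart of the paper is the description of these relations. Relations between rational slopes come from the torus. An irrational slope enters a relation only when an automorphism explains it (Theorem \ref{thm:local}). For slopes with bounded partial quotients we use an auxiliary polynomial, followed by the simple connectedness of the surface. This step follows the scheme of \cite{GZ}, which relies on Xie's algebraicity criterion \cite{Xie2}; our version does not need an invariant slope. The other slopes require a different argument.

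\subsection{The Picard parameter $D=4$}
The surface $\cM_4$ is a quotient of $\G_m^2$, and the periodic points of every loxodromic automorphism are the images of the torsion points. On products of copies of $\cM_4$, the problem is therefore solved by Laurent's theorem \cite{Lau}. In our proof, the number $\kappa=D-4$ is the first nonlinear coefficient of the B\"ottcher coordinates.

\subsection{Plan of the paper}
Section \ref{sec:traces} collects facts on traces and automorphisms. The Green functions are constructed in Section \ref{sec:green}, and the B\"ottcher coordinates in Section \ref{sec:bottcher}. Section \ref{sec:curves} describes their relations along a curve. Section \ref{sec:equi} contains the arithmetic part. Theorem \ref{thm:A} is proved in Section \ref{sec:proofA}, and the remaining statements in Section \ref{sec:fixed}.

\section{Traces and automorphisms}\label{sec:traces}

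\subsection{The Farey graph}
Write $m\wedge m'$ for the determinant of two vectors. An \emph{edge} is a basis $(a,b)$ of $\Z^2$. Its \emph{cone} is $\R_+a+\R_+b$, and its \emph{children} are $(a,a+b)$ and $(a+b,b)$. A \emph{path} is an infinite sequence of edges, each a child of the preceding one. A nonzero vector $\xi\in\R^2$ is \emph{rational} or \emph{irrational} according to its slope. An irrational $\xi$ lies in all the cones of a path, unique up to its first terms, which we call the path of $\xi$. Two consecutive convergents $a,b$ of $\xi$, in this order, form an edge of this path, and then $\xi=\alpha a+\beta b$ with $0<\alpha<\beta$.

The traces $x_m=x_{-m}\in\Z[x,y,z]$ have degree $O(\|m\|)$. They are determined by $(x_{e_1},x_{e_2},x_{e_1+e_2})=(x,y,z)$ and by the identities
\begin{equation}\label{eq:vieta}
x_{a+b}+x_{a-b}=x_ax_b,\qquad x_{a+b}\,x_{a-b}=x_a^2+x_b^2-D,
\end{equation}
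valid for every edge. If $x_a=t+t^{-1}$ and $y_n=x_{b+na}$, then $y_{n+1}=x_ay_n-y_{n-1}$. Hence
\begin{equation}\label{eq:fan}
y_{n+1}-t^{-1}y_n=t^n(y_1-t^{-1}y_0),\qquad (y_1-t^{-1}y_0)(y_1-ty_0)=D-x_a^2 .
\end{equation}

\subsection{The automorphism group}
Let $\Gamma$ be the group generated by the Vieta involutions, the permutations of the coordinates and the changes of two signs. We have $\Aut(\cM_D)=\Gamma$ for every $D$ (see \cite{ElH,Per}). The quotient of $\Gamma$ by the sign changes is $\PGL_2(\Z)$, and $x_{\gamma m}\circ\gamma=\pm x_m$ for $\gamma\in\Gamma$. For each edge, the map $g_{a,b}=(x_a,x_b,x_{a+b})$ lies in $\Gamma$. The Dehn twist $T_a\in\Gamma$ preserves $x_a$ and shifts the sequence $(y_n)$. It acts linearly on each conic $\{x_a=t+t^{-1}\}$, with eigenvalues $t^{\pm1}$. A loxodromic automorphism has irrational eigenlines and preserves no curve \cite[Corollary 3.4]{Can}. In particular, its periodic points are algebraic over $\Q(D)$.

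If $D\neq4$, all fibres of $x_a$ are reduced. The fibres over $\pm2$ are pairs of disjoint lines, those over $\pm\sqrt D$ are pairs of crossing lines, and the others are copies of $\C^\times$. The surface is smooth, except for one node when $D=0$.

\begin{lemme}\label{lem:iso}
If $D,D'\neq4$ and $\phi:\cM_D\to\cM_{D'}$ is an isomorphism, then $D=D'$ and $\phi\in\Gamma$.
\end{lemme}
\begin{proof}
The automorphism $\phi^{-1}T_{e_1}\phi$ has infinite order and preserves the fibres of $x\circ\phi$. It is not loxodromic, so one of its powers is a nontrivial power of some $T_a$. Thus $x\circ\phi$ is a polynomial in $x_a$. This polynomial has degree $1$, because the general fibre of $x\circ\phi$ is irreducible. Comparing the disconnected fibres gives $x\circ\phi=\pm x_a$. Comparing the singular fibres gives $D=D'$.
\end{proof}

\begin{lemme}\label{lem:pi1}
If $D\ne4$, the smooth locus of $\cM_D$ is simply connected.
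\end{lemme}
\begin{proof}
The fibres of $x$ are reduced, so the fundamental group is generated by the core loop of a general fibre \cite[Lemma 1.5]{Nori}. The monodromy around $x=2$ reverses this loop, so the group has order at most $2$. If $D\neq0$, the loop is the vanishing cycle at the smooth point $(\sqrt D,0,0)$, and it is trivial.

If $D=0$, the functions $X=x/z$ and $Y=y/z$ identify $\{xyz\neq0\}$ with the open subset $\{XY(1+X^2+Y^2)\neq0\}$ of $\A^2$. Its coordinate ring is factorial, and its units are generated by $x,y,z$ and the constants. So an \'etale double cover is given by the square root of a monomial in $x,y,z$. Each coordinate vanishes to order $1$ along a line on which the other two do not vanish identically. All the exponents are therefore even, and the cover is trivial.
\end{proof}

\section{Green functions of real slopes}\label{sec:green}

In this section $p=(x,y,z)$ has coordinates in an algebraically closed valued field of characteristic zero, and $D=x^2+y^2+z^2-xyz$. Let $\delta=1$ if the field is archimedean, with its usual absolute value, and $\delta=0$ otherwise. Put
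\[
\Lambda=\delta+\log^+\|p\|,\qquad \Lambda_D=\delta+\log^+|D|,\qquad l_m=\log^+|x_m| .
\]
The constants $C$ below depend neither on the field nor on $p$. Replacing $p$ by $g_{a,b}(p)$ changes $\Lambda$ by a bounded factor. By \eqref{eq:vieta},
\begin{equation}\label{eq:triangle}
l_{a\pm b}\le l_a+l_b+C\Lambda_D\qquad\text{for every edge }(a,b).
\end{equation}
For primitive $m$ and $s\in\R$, define $G_{sm}=|s|\cdot\big|\log|t_m|\big|$. We have $|G_m-l_m|\le\delta\log2$.

\subsection{Escaping edges}
An edge is \emph{escaping} if $|x_a|,|x_b|>2^\delta$ and $|x_{a-b}|<2^{-\delta}|x_ax_b|$. It is \emph{positive} if $a$ and $b$ have nonnegative coordinates. The next lemma is a form of the classical escape criteria of \cite{Suto,Bow}.

\begin{lemme}\label{lem:escape}
The children of an escaping edge $(a,b)$ are escaping, and
\begin{equation}\label{eq:E}
|G_\xi-\alpha l_a-\beta l_b|\le\delta(\alpha+\beta)
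\end{equation}
for rational $\xi=\alpha a+\beta b$ in its cone. A positive edge with $|x_a|,|x_b|>B:=\max(2^\delta,\|p\|)$ is escaping.
\end{lemme}
\begin{proof}
On an escaping edge, $2^{-\delta}|x_ax_b|\le|x_{a+b}|\le2^\delta|x_ax_b|$. This shows that the children are escaping, and \eqref{eq:E} follows by induction. For the last assertion, the edge is not $(e_1,e_2)$, so we may assume that it is a child of the positive edge $(a,b-a)$. If $|x_{b-a}|>B$, this parent is escaping by induction. Otherwise $|x_{b-a}|<|x_b|<2^{-\delta}|x_ax_b|$.
\end{proof}

\begin{lemme}\label{lem:approx}
Let $(a,b)$ be a child of the positive edge $(a,b-a)$, and let $\xi=\alpha a+\beta b$ be rational, with $0\le\alpha\le\beta$. Then
\[
l_a\le l_b+C\Lambda\qquad\text{and}\qquad |G_\xi-\alpha l_a-\beta l_b|\le C\beta\Lambda ,
\]
with an absolute constant $C$.
\end{lemme}
\begin{proof}
If $|x_a|,|x_{b-a}|>B$, the parent is escaping and $l_a\le l_b$. Otherwise the first inequality is trivial or follows from \eqref{eq:triangle}. Iterating \eqref{eq:triangle} gives $G_\xi\le\alpha l_a+\beta l_b+C\beta\Lambda$.

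It remains to bound $G_\xi$ from below. If $l_b\le C'\Lambda$, for a large constant $C'$, we use $G_\xi\ge0$. If $|x_a|,|x_b|>B$, we use \eqref{eq:E}. In the remaining case, $|x_a|\le B$ and $l_b>C'\Lambda$. Then $l_{a+b}\ge l_b-C\Lambda>\log B$ by \eqref{eq:triangle}, so $(b,a+b)$ is escaping. We apply \eqref{eq:E} to $\xi=(\beta-\alpha)b+\alpha(a+b)$.
\end{proof}

\subsection{Irrational slopes}
\begin{prop}\label{prop:green}
Let $\xi$ be irrational.
\begin{enumerate}
\item The limit $G_\xi$ of $G_{\xi'}$, as rational $\xi'$ tend to $\xi$, exists. Moreover $|G_{\xi'}-G_\xi|\le o(1)\Lambda$ as $\xi'\to\xi$ in $\R^2$, uniformly in the field and in $p$.
\item If $G_\xi(p)>0$, the edges $(a,b)$ of the path of $\xi$ are eventually escaping, and $l_a,l_b\to\infty$.
\end{enumerate}
Let now $(a,b)$ be an edge and let $s\geq1$, $n=\lfloor s\rfloor$. With the notation of \eqref{eq:fan}, for either root $t$ and with $C$ depending only on the edge,
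\begin{equation}\label{eq:R}
\log^+|y_n|\le G_{b+sa}+C\Lambda,\qquad n\log|t|\le G_{b+sa}+C\Lambda-\log|y_1-t^{-1}y_0| .
\end{equation}
\end{prop}
\begin{proof}
After a change of basis, $\xi$ lies in the positive quadrant. Apply Lemma \ref{lem:approx} to two consecutive convergents $a,b$ of $\xi$. It applies to all rational vectors near $\xi$, and $\beta\to0$ as the convergents grow. This gives (1), and shows that Lemmas \ref{lem:escape} and \ref{lem:approx} hold for irrational vectors too. If $G_\xi(p)>0$, the two inequalities of Lemma \ref{lem:approx} force $l_b\to\infty$ along the convergents. So (2) follows from Lemma \ref{lem:escape}.

The first inequality of \eqref{eq:R} is Lemma \ref{lem:approx} for the edge $(a,b+na)$, in the basis $(a,b)$. The second follows from it, by \eqref{eq:fan} and \eqref{eq:triangle}.
\end{proof}

We have $G_{s\xi}=|s|G_\xi$ and $G_{\gamma\xi}\circ\gamma=G_\xi$. So if $\xi$ is an eigenvector of a loxodromic automorphism, then $G_\xi$ vanishes at its periodic points. Over $\C$, each $G_\xi$ is continuous and plurisubharmonic. By (1), \eqref{eq:R} and \eqref{eq:fan},
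\begin{equation}\label{eq:lsc}
\liminf G_{\eta_N}(p_N)\ge G_\eta(p)\qquad\text{when }\eta_N\to\eta\ne0,\ p_N\to p,
\end{equation}
unless $\eta$ is proportional to a primitive vector $a$ with $x_a(p)^2=D$.

\begin{lemme}\label{lem:proper}
If $\xi\wedge\eta\neq0$, then $\log^+\|p\|\le C(G_\xi+G_\eta+\Lambda_D)$, with $C=C(\xi,\eta)$.
\end{lemme}
\begin{proof}
Choose a Farey triangle whose interior meets the geodesic from $\xi$ to $\eta$, or that has this geodesic as a side. After rescaling and possibly exchanging $\xi$ and $\eta$, we get an edge $(a,b)$ with $\xi=b+sa$ and $\eta=b+s'a$, where $s\ge1$ and $s'\le0$. By the symmetry $n\mapsto1-n$, we may assume $|y_1|\ge|y_0|$. By \eqref{eq:triangle}, it suffices to prove $G_\xi\ge\log|y_1|-C\Lambda_D$ when $\log|y_1|>C'\Lambda_D$.

If $|x_a|>2^\delta$, then $|y_{j+1}|\ge2^{-\delta}|x_ay_j|\geq|y_j|$ for $j\ge1$. If $|x_a|\le2^\delta$, then $\log|y_j|\ge\log|y_1|-Cj\Lambda_D$ by \eqref{eq:triangle}. In both cases the edge $(b+na,b+(n+1)a)$, with $n=\lfloor s\rfloor$, is escaping. We conclude by \eqref{eq:E}.
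\end{proof}

In particular $(x_a,x_b):\cM_D\to\A^2$ is finite for any two distinct simple closed curves.

\begin{lemme}\label{lem:branch}
Suppose that the coordinates of $p$ lie in a discretely valued subfield, with $|D|\le1<\|p\|$. There is a unique primitive vector $\pm\nu$ with $|x_\nu|\le1$, and $G_\xi(p)>0$ whenever $\xi\wedge\nu\neq0$.
\end{lemme}
\begin{proof}
Choose an edge that minimises $l_a+l_b+l_{a+b}$. If all three terms were positive, with $l_{a+b}$ the largest, then \eqref{eq:vieta} would give $l_{a-b}<l_{a+b}$, a contradiction. So $\nu$ exists. The rest follows from Lemma \ref{lem:proper}.
\end{proof}

Apply this to a branch at infinity of a curve in $\cM_D$. For irrational $\xi$, Proposition \ref{prop:green}(2) shows that the pole orders of the traces along the path of $\xi$ tend to infinity. By \eqref{eq:E}, the function $G_\xi$ tends to infinity along the branch.

\section{B\"ottcher coordinates}\label{sec:bottcher}

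We now work over $\C$, with $\kappa=D-4\neq0$. For a periodic path, the coordinates below conjugate the corresponding automorphism to a monomial map near infinity, as in \cite{Can}.

\subsection{Construction}
Fix $R$ large in terms of $D$. Let $t_m$ denote the eigenvalue of modulus $\geq1$, and set
\[
\cU_{a,b}=\{p\in\cM_D:\ |t_a|,|t_b|>R,\ |x_{a+b}|>|x_{a-b}|\}.
\]
The functions $t_a,t_b$ identify $\cU_{a,b}$ with $\{|t|>R\}^2$, and $(a,b)$ is escaping on this set. The Markov equation can be written
\begin{equation}\label{eq:factor}
\big(x_{a+b}-t_at_b-(t_at_b)^{-1}\big)\big(x_{a+b}-t_at_b^{-1}-t_a^{-1}t_b\big)=\kappa .
\end{equation}
Put $X=t_a^{-2}$, $Y=t_b^{-2}$ and $t_{a+b}=t_at_bE$. Then $(E-1)(E-X)(E-Y)(E-XY)=\kappa XYE^2$. So $E$ is a convergent series with coefficients in $\Z[D]$, of the form
\[
E(X,Y)=1+\kappa XY\,(1+O(X,Y)).
\]

Let $\varpi=((a_N,b_N))_{N\geq 0}$ be a path starting at $(a,b)$. The sets $\cU_{a_N,b_N}$ increase. A local choice of $\log t_a$ and $\log t_b$ determines logarithms $\ell(m)=\log t_m$ for all primitive $m$ in the cone, through $\log E$. Let $\lambda_N:\R^2\to\C$ be the linear map that agrees with $\ell$ at $a_N$ and $b_N$. The difference $\lambda_{N+1}-\lambda_N$ is $\log E(t_{a_N}^{-2},t_{b_N}^{-2})$ times an integral linear form of size $O(\|a_N+b_N\|)$. On the other hand, $|t_m|$ grows exponentially with $\|m\|$. So $\lambda_N$ converges to some $\lambda$. Define
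\[
U^m=e^{\lambda(m)}\quad(m\in\Z^2),\qquad u=U^a,\quad v=U^b .
\]
The ratios $u/t_a$ and $v/t_b$ lie in $1+XY\,\Z[D][[X,Y]]$. They are uniformly close to $1$, and they depend continuously on $\varpi$, viewed as a sequence of binary choices. Hence $(u,v)$ is injective on $\cU_{a,b}$ and has an inverse $\Psi_\varpi$ on $\{|u|,|v|>2R\}$. The functions $x_a/u$, $x_b/v$ and $x_{a+b}/(uv)$ are power series in $u^{-2}$ and $v^{-2}$.

Let $\varpi$ be the path of an irrational vector $\xi$. By Proposition \ref{prop:green}(2), the open set $\{G_\xi>0\}$ is the increasing union of the $\cU_{a_N,b_N}$. The $U^m$ are holomorphic on it, they define an injective map to $\G_m^2$, and $G_\xi=\Re\lambda(\xi)$ by \eqref{eq:E}. We write $\omega_\xi(m)=d\lambda(m)$, and extend this $\C$-linearly to $m\in\C^2$. Thus $\omega_\xi(\xi)=2\partial G_\xi$.

\begin{lemme}\label{lem:exp}
Let $\varpi$ be a path starting at $(a,b)$.
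\begin{enumerate}
\item Let $\eta=b-\rho a$ with $1\le\rho\le2$. As $v\to\infty$ with $u$ fixed,
\[
G_\eta\circ\Psi_\varpi=\log|v|-\rho\log|u|+\Re\big(c(u)v^{-2}\big)+O(v^{-4}),
\]
where $c$ is a nonzero rational function.
\item If the second edge of $\varpi$ is $(a+b,b)$, then
\begin{align}
x_a&=u+u^{-1}-\kappa u^{-1}v^{-2}-2\kappa u^{-j}v^{-4}+O(uv^{-6}),\label{eq:exp1}\\
\log(t_a/u)&=-\kappa\,\frac{(uv)^{-2}}{1-u^{-2}}+O(v^{-4}),\label{eq:exp2}
\end{align}
where $j\in\{1,3\}$ depends only on the third edge.
\end{enumerate}
\end{lemme}
\begin{proof}
(1) Let $t=t_a$ and write $y_n=\theta t^n+\theta't^{-n}$. By \eqref{eq:fan}, $\theta\theta'=1-\kappa/(x_a^2-4)$. We have $t=u+O(v^{-2})$ and $\theta=v+O(v^{-1})$. For each $n\in\Z$,
\[
\ell_n:=\log t_{b+na}=\log\theta+n\log t-\frac{\kappa}{x_a^2-4}\,\theta^{-2}t^{-2n}+O(v^{-4}).
\]
Let $(b+na,b+(n+1)a)$, $n\ge0$, be the first edge of $\varpi$ that does not contain $a$. Up to $O(v^{-4})$, the map $s\mapsto\lambda(b+sa)$ is the affine interpolation of $\ell_n$ and $\ell_{n+1}$. If there is no such edge, it equals $\log\theta+s\log t$. For large $v$ the point lies in $\cU_{b-2a,b-a}$, so $G_\eta=\Re((\rho-1)\ell_{-2}+(2-\rho)\ell_{-1})+O(v^{-4})$. Subtracting $\Re\lambda(\eta)$, we obtain the formula with
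\[
c(u)=-\kappa\,(u-u^{-1})^{-2}\big((\rho-1)u^4+(2-\rho)u^2-\chi(u^{-2})\big)
\]
for some polynomial $\chi$. This function is not zero.

(2) We have $\lambda(a)=\ell(a+b)-\ell(b)\pm\log E(t_b^{-2},t_{a+b}^{-2})+O(v^{-6})$, where the sign depends on the third edge. Hence
\[
w_-:=t_{a+b}/t_b=u\big(1\mp\kappa u^{-2}v^{-4}+O(v^{-6})\big),\qquad w_+:=t_{a+b}t_b=uv^2\big(1+O(v^{-4})\big).
\]
Equation \eqref{eq:factor} for the edge $(a+b,-b)$ gives
\[
x_a=w_-+w_-^{-1}-\frac{\kappa}{w_++w_+^{-1}-x_a}=w_-+w_-^{-1}-\kappa w_+^{-1}-\kappa x_aw_+^{-2}+O(v^{-6}).
\]
The coefficient of $v^{-4}$ is $-\kappa u^{-2}\big((u+u^{-1})\pm(u-u^{-1})\big)$. This proves \eqref{eq:exp1}, and \eqref{eq:exp2} follows.
\end{proof}

\subsection{The coordinates do not extend across the Julia set}
The next result plays the part that the non-smoothness theorem of Cantat and Dujardin \cite{CD} plays in \cite{GZ}.

\begin{prop}\label{prop:halfdisc}
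Let $\xi$ be irrational. There is no bounded holomorphic map $p$ from a half-disc $\{\Re\zeta>0,\ |\zeta|<\epsilon\}$ to $\{G_\xi>0\}$ such that $G_\xi(p(\zeta))=\Re\zeta$ and each function $\log U^m\circ p$ is bounded.
\end{prop}
\begin{proof}
Suppose that $p$ exists. Let $\langle m\rangle=(e_1\wedge m)/(e_1\wedge\xi)$. Then, for a real constant $c$,
\begin{equation}\label{eq:line}
\log U^m(p(\zeta))=\langle m\rangle(\zeta+ic)+O(|\xi\wedge m|).
\end{equation}
Let $(c_N)$ be the convergents of $\xi$. The edges $(a_N,b_N)=(c_N,c_N+c_{N-1})$ belong to the path of $\xi$, and $\xi\wedge a_N$ and $\xi\wedge b_N$ tend to $0$. Pass to a subsequence such that $\rho_N=\langle b_N\rangle/\langle a_N\rangle$ tends to some $\rho\in[1,2]$, and the paths of $\xi$ starting at these edges converge as sequences of binary choices. Let $\varpi$ be the limit path, started at $(e_1,e_2)$.

Fix $(k,l)\in\Z^2\setminus\{0\}$. The nonzero lattice vectors $ka_N+lb_N$ approach the irrational line $\R\xi$, so $|\langle ka_N+lb_N\rangle|\to\infty$. By Weyl's criterion, the arcs $s\mapsto(e^{is\langle a_N\rangle},e^{is\langle b_N\rangle})$, $|s|<\epsilon/2$, equidistribute in the compact torus. Fix $r>\log 2R$. By \eqref{eq:line}, each point $(u,v)$ of the torus $\{|u|=e^r,|v|=e^{\rho r}\}$ is the limit of $(U^{a_N},U^{b_N})(p(\zeta_N))$ for suitable points $\zeta_N=r/\langle a_N\rangle+is_N$. Therefore $q_N=g_{a_N,b_N}(p(\zeta_N))$ tends to $\Psi_\varpi(u,v)$.

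The vector $b_N-\rho_Na_N$ is a multiple of $e_1$ and tends to $0$. Since $p$ is bounded,
\[
G_{e_2-\rho_Ne_1}(q_N)=G_{b_N-\rho_Na_N}(p(\zeta_N))\longrightarrow0 .
\]
Put $\eta=e_2-\rho e_1$. By \eqref{eq:lsc}, the function $G_\eta\circ\Psi_\varpi$ vanishes on a dense subset of the torus, hence on all of it. Now fix $u$ with $|u|=e^r$ and $c(u)\neq0$, where $c(u)$ is given by Lemma \ref{lem:exp}(1). The function $G_\eta\circ\Psi_\varpi(u,v)-\log|v|+\rho r$ is bounded and subharmonic on $|v|\geq e^{\rho r}$, and it vanishes on the boundary circle. So it is $\le0$. By Lemma \ref{lem:exp}(1), it takes positive values near infinity. This is a contradiction.
\end{proof}

\begin{cor}\label{cor:disc}
Let $\xi$ be irrational, let $p:\Delta\to\cM_D$ be a holomorphic disc, and let $\Omega\neq\Delta$ be a component of $\{G_\xi\circ p>0\}$. The forms $p^*\omega_\xi(m)$ do not all extend holomorphically from $\Omega$ to $\Delta$.
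\end{cor}
\begin{proof}
Otherwise $G_\xi\circ p=\Re L$ on $\Omega$, for a nonconstant holomorphic function $L$ on $\Delta$, and $\Omega$ is a component of $\{\Re L>0\}$. Near a boundary point of $\Omega$ at which $dL\ne0$, we obtain a half-disc that Proposition \ref{prop:halfdisc} excludes.
\end{proof}

\section{Relations along an algebraic curve}\label{sec:curves}

Let $\cC$ be a smooth affine curve, and let $\mathfrak b$ be a point at infinity of $\cC$. Let $p:\cC\to\cM_D$ be a regular map that tends to infinity at $\mathfrak b$, and let $\xi$ be irrational. By Lemma \ref{lem:branch} and Proposition \ref{prop:green}(2), a punctured neighbourhood of $\mathfrak b$ is mapped into some $\cU_{a,b}$ on the path of $\xi$. So each $U^m\circ p$ is a meromorphic germ at $\mathfrak b$. Take a rational function on $\cC$ as local parameter. By Eisenstein's theorem on algebraic series and the integrality of $u/t_a$ and $v/t_b$, the Laurent coefficients of these germs lie in a finitely generated ring.

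\subsection{Transcendence}
A rational $1$-form on the completion of $\cC$ is \emph{logarithmic} if it has at most simple poles. The next lemma is a standard use of the Cartier operator (compare \cite{Katz}).

\begin{lemme}\label{lem:cartier}
Let $u_1,\dots,u_r$ be nonzero meromorphic germs at $\mathfrak b$ whose coefficients lie in a finitely generated ring. The space of $c\in\C^r$ with $\sum c_i\,d\log u_i=0$ is defined over $\Q$. So is the space of $c$ for which this sum is a logarithmic form.
\end{lemme}
\begin{proof}
Let $F$ be $0$, or the space of logarithmic forms with poles in a large finite set. Choose a maximal subfamily $(d\log u_i)_{i\in I}$ that is independent modulo $F$. For $j\notin I$, write $d\log u_j\equiv\sum_{i\in I}c_{ij}\,d\log u_i\pmod F$. Spread all the data over a finitely generated ring $\mathcal R\subset\C$. After localising $\mathcal R$, the curve and the poles have good reduction, the $u_i$ are invertible series, and a minor that expresses the independence modulo $F$ is a unit.

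Reduce modulo a maximal ideal of $\mathcal R$, of residue characteristic $q$. The Cartier operator fixes each $d\log u_i$, preserves the reduction of $F$, and is $q^{-1}$-linear. So the reduction of $c_{ij}$ lies in $\mathbf F_q$. This holds for every maximal ideal, so $c_{ij}$ is algebraic, and it is rational by Chebotarev's theorem.
\end{proof}

\begin{prop}\label{prop:transc}
Let $D\neq4$ and let $\xi$ be irrational.
\begin{enumerate}
\item The germ of $p^*\partial G_\xi$ at $\mathfrak b$ is not a logarithmic form.
\item For $m\in\Z^2\setminus\{0\}$, the germ $U^m\circ p$ is not constant.
\end{enumerate}
\end{prop}
\begin{proof}
Let $\Omega\subset\cC$ be the component of $\{G_\xi\circ p>0\}$ adjacent to $\mathfrak b$.

(1) Otherwise, as $\xi$ is irrational, Lemma \ref{lem:cartier} shows that all the forms $p^*\omega_\xi(m)$ are logarithmic near $\mathfrak b$, hence on $\Omega$. The boundary of $\Omega$ is infinite, because a positive harmonic function on an algebraic curve is constant. A small disc around a boundary point that is not a pole contradicts Corollary \ref{cor:disc}.

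(2) We may assume that $m$ is primitive and that $\cC$ is the normalisation of a closed curve in $\cM_D$. Then $G_\xi\circ p$ is proper. Suppose that $U^m\circ p$ is constant near $\mathfrak b$, hence on $\Omega$. Complete $m$ to a basis $(m,m')$ such that $w=U^{m'}\circ p$ satisfies $G_\xi\circ p=c\log|w/w_0|$, with $c>0$. The map $w:\Omega\to\{|w|>|w_0|\}$ is proper and generically injective, so it is biholomorphic. Its inverse, evaluated at $w_0e^{\zeta/c}$, contradicts Proposition \ref{prop:halfdisc}.
\end{proof}

\subsection{Rigidity}
\begin{thm}\label{thm:local}
Let $D,D'\neq4$ and let $\xi,\xi'$ be irrational. Let $p:\cC\to\cM_D$ and $p':\cC\to\cM_{D'}$ be regular maps that tend to infinity at $\mathfrak b$. Suppose that $G_\xi\circ p$ and $G_{\xi'}\circ p'$ are proportional near $\mathfrak b$. Then $D=D'$, and there is $\gamma\in\Gamma$ with $p'=\gamma\circ p$ and $\gamma\xi\in\R\xi'$.
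\end{thm}

The rest of this section proves the theorem. Rescale $\xi'$ so that the two functions are equal. Primes refer to the objects attached to $p'$ and $\xi'$, and we omit the pullbacks by $p$ and $p'$.

By Lemma \ref{lem:cartier}, the space $\{(m,m'):\omega_\xi(m)=\omega_{\xi'}(m')\}$ is defined over $\Q$. It contains $(\xi,\xi')$, so both of its projections to $\C^2$ are onto. They are injective by Proposition \ref{prop:transc}(2). So the space is the graph of some $A\in\GL_2(\Q)$, and near $\mathfrak b$
\begin{equation}\label{eq:A}
A\xi=\xi',\qquad \lambda'(Am)=\lambda(m)+\text{constant}.
\end{equation}
Let $d(m)$ be the pole order of $U^m$ at $\mathfrak b$. This is a linear form with $d(\xi)>0$ and $d'\circ A=d$. For an edge $(a,b)$ far along the path of $\xi$, we have $d(a)\asymp\|a\|$ and $d(b)\asymp\|b\|$. Writing $\xi=\alpha a+\beta b$, we also get
\begin{equation}\label{eq:dioph}
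|\xi\wedge a|=\beta\le d(\xi)/d(b),\qquad|\xi\wedge b|=\alpha\le d(\xi)/d(a).
\end{equation}

\subsection{Bounded partial quotients}
Suppose that $\xi$, and hence $\xi'$, has bounded partial quotients. Let $(a_N,b_N)$ be the path of $\xi$ and put $d_N=d(a_N+b_N)$. Then $d(a_N)\asymp d(b_N)\asymp d_N\asymp d_{N+1}$. Let $(a'_N,b'_N)$ be the first edge $(a',b')$ of the path of $\xi'$ with $d'(a'+b')\geq d_N$. By \eqref{eq:dioph}, the determinants of $Aa_N$ and $Ab_N$ against $a'_N$ and $b'_N$ are bounded. So the matrix of $A$ in these bases takes finitely many values. Put $g_N=g_{a_N,b_N}$ and $g'_N=g_{a'_N,b'_N}$. Let $\cC_N\subset\A^6$ be the image of $(g_Np,g'_Np')$.

\begin{lemme}\label{lem:hilbert}
The restrictions to $\cC_N$ of the polynomials of degree $\le k$ form a space of dimension at most $Ck^2$, where $C$ is independent of $N$ and of $k\geq1$.
\end{lemme}
\begin{proof}
Such a polynomial gives a function on $\cC$ with at most $C_1kd_N$ poles. Near $\mathfrak b$, it is a series in the monomials $(uvu'v')^k\,u^{-i_1}v^{-i_2}u'^{-i_3}v'^{-i_4}$, with $i_j\geq0$. Here $u,v,u',v'$ are the coordinates of the two edges, and their pole orders are $\asymp d_N$. The monomials with $\sum i_j>C_2k$ vanish at $\mathfrak b$ to order $>C_1kd_N$. So the function is zero as soon as the sum of its remaining terms is zero. By \eqref{eq:A}, each remaining monomial is a constant times $u^\alpha v^\beta$, where $\alpha,\beta$ are rational numbers of size $O(k)$ with bounded denominators. These span a space of dimension $O(k^2)$.
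\end{proof}

Fix a nonprincipal ultrafilter, and let $\mathbf k$ be the corresponding ultrapower of $\C$. It is abstractly isomorphic to $\C$. For $s\ge0$, consider the polynomials over $\mathbf k$ whose $N$-th component vanishes on $\cC_{N+s}$ for almost all $N$. They form a prime ideal, which defines a subvariety $Z_s$ of $\cM_D\times\cM_{D'}$ over $\mathbf k$. It dominates both factors, because the degrees of the two projections of $\cC_N$ tend to infinity by Lemma \ref{lem:branch}. By Lemma \ref{lem:hilbert}, $Z_s$ is a surface whose degree is bounded independently of $s$.

For fixed $s$, the elements $g_{N+s}g_N^{-1}$ and $g'_{N+s}g_N'^{-1}$ take finitely many values. Call $h_s$ and $h'_s$ their values for almost all $N$. Then $Z_s=(h_s\times h'_s)(Z_0)$. The $h_s$ are the maps $g_{a,b}$ attached to the edges of a path with bounded partial quotients. This path converges to an irrational slope. By Lemma \ref{lem:branch}, $\deg h_s(B)\to\infty$ for every curve $B\subset\cM_D$ over $\mathbf k$. The same holds for $h_s'$.

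Surfaces of bounded degree form a bounded family. So $Z_s\to\cM_D$ is finite and \'etale outside a curve whose degree is bounded independently of $s$. If $Z_0\to\cM_D$ failed to be finite and \'etale over the generic point of a curve $B$, the curves $h_s(B)$ would have bounded degree, which is impossible. Hence this map is finite and \'etale outside a finite set. By Lemma \ref{lem:pi1} it is birational. Its inverse is regular outside a finite set, hence everywhere by normality. The same applies to the other projection. By Lemma \ref{lem:iso}, $D=D'$ and $Z_0$ is the graph of some $\phi\in\Gamma$.

Thus $p'=\gamma_Np$ for infinitely many $N$, where $\gamma_N=g_N'^{-1}\phi g_N$. The vectors $\gamma_Na_N$ and $\gamma_Nb_N$ are fixed combinations of $a'_N$ and $b'_N$. By \eqref{eq:dioph}, $\gamma_N\xi$ is bounded and $\xi'\wedge\gamma_N\xi\to0$. Moreover $\gamma_N\nu=\pm\nu'$, where $\nu,\nu'$ are given by Lemma \ref{lem:branch} at $\mathfrak b$. So the matrices $\gamma_N$ are bounded. An element $\gamma$ that occurs infinitely often satisfies $\gamma\xi\in\R\xi'$.

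\subsection{Unbounded partial quotients}
Let $(a,b)$ run through pairs of consecutive convergents of $\xi$ with $d(b)/d(a)\to\infty$. Write $Aa=ra'$, with $a'$ primitive and $r>0$. By \eqref{eq:dioph} and Legendre's criterion, $a'$ is a convergent of $\xi'$. The next convergent $b'$ satisfies $d'(b')\asymp|\xi'\wedge a'|^{-1}\asymp d(b)$. Write $Ab=sb'+s'a'$. The vectors $\xi$ and $\xi'$ are positive multiples of $b+\theta a$ and $b'+\theta'a'$, with $0<\theta,\theta'<1$. So $s=|\det A|/r$ and $s'=s\theta'-r\theta$. It follows that $r,s,s'$ take finitely many values. We use Lemma \ref{lem:exp}(2) for both edges, and write $t=t_a$, $t'=t_{a'}$.

Let $r=k/l$. By \eqref{eq:A} and \eqref{eq:exp2}, the function $t'^k/t^l$ agrees with a constant at $\mathfrak b$, to an order $\ge cd(b)$ with $c>0$. It is a rational function of degree $O(d(a))$ on a cover of $\cC$ of degree at most $4$. So it is constant when $d(b)/d(a)$ is large. Hence $r\log(t'/u')=\log(t/u)$, that is
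\begin{equation}\label{eq:compare}
r\kappa'\frac{(u'v')^{-2}}{1-u'^{-2}}+O(v'^{-4})=\kappa\frac{(uv)^{-2}}{1-u^{-2}}+O(v^{-4}).
\end{equation}
Comparing the orders at $\mathfrak b$ gives $(s-1)d'(b')+(r+s'-1)d'(a')=0$. Since $d'(b')/d'(a')\to\infty$, we get $s=1$ and $r+s'=1$. Thus $A(a+b)=a'+b'$, and $u'v'/(uv)$ is constant.

Now \eqref{eq:compare} shows that $1-u'^{-2}$ is a constant multiple of $1-u^{-2}$, up to order $d(b)$. The constant is $1$, so $d'(a')=d(a)$. Therefore $r=1$, $s'=0$, $\theta'=\theta$, and
\[
u'=\pm u,\qquad v'=c_0v,\qquad \kappa=\kappa'c_0^{-2}
\]
for some constant $c_0$. Then $t'=\pm t$ and $x_{a'}=\pm x_a$. In \eqref{eq:exp1}, the exponent $j$ is the same for both edges, and the error term has higher order than $u^{-3}v^{-4}$. Comparing the terms in $v^{-4}$ gives $\kappa=\kappa'c_0^{-4}$. So $c_0=\pm1$ and $D=D'$. The two paths are the same sequence of choices, and $(u',v')=(\pm u,\pm v)$. Hence $g_{a',b'}p'$ and $g_{a,b}p$ differ by a change of two signs, or are equal. This gives $p'=\gamma p$ for an element $\gamma$ with matrix $A$, and completes the proof of Theorem \ref{thm:local}.\qed

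\section{Periodic points and equidistribution}\label{sec:equi}

Let $\mathbf D=(D_1,\dots,D_n)$ with $D_i\neq4$, and let $V\subset\prod\cM_{D_i}$ be irreducible, with coordinates $p_i\in\cM_{D_i}$. For each $i$, let $\xi_i^+,\xi_i^-$ be independent vectors, each of them irrational or primitive.

\begin{dfn}\label{dfn:small}
We say that $V$ is \emph{small} for $(\xi_i^\pm)$ if it contains a sequence $(P_N)$ with the following two properties.
\begin{enumerate}
\item[(i)] The $i$-th coordinate of $P_N$ is fixed by a loxodromic automorphism whose eigenlines tend to $\R\xi_i^+$ and $\R\xi_i^-$ as $N\to\infty$.
\item[(ii)] The sequence is Zariski dense, and each proper subvariety of $V$ defined over $\overline{\Q(\mathbf D)}$ contains only finitely many of its terms.
\end{enumerate}
\end{dfn}

In this section $V$ is small, and no $p_i$ is constant on $V$. Note that $V$ is defined over $\overline{\Q(\mathbf D)}$.

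\subsection{Heights}
Let $\cV\subset(\A^3)^n$ be the smallest subvariety defined over $\Qbar$ that contains $V$. The $D_i$ are regular functions on $\cV$. By Noether normalisation, there are integral linear forms $\mathbf s=(s_1,\dots,s_e)$ in the $D_i$ that give a finite surjective map from the closure of $\mathbf D(\cV)$ to $\A^e$. The $\Qbar$-Zariski closure of $P_N$ dominates $\A^e$. So we can choose in it an algebraic point $q_N$ at which all the $s_l$ are roots of unity. A diagonal argument makes $(q_N)$ generic in $\cV$. The point $q_N$ is fixed by the same elements of $\Gamma$ as $P_N$, and $\mathbf D(q_N)$ has bounded height.

Let $h$ be the Weil height. For an algebraic point of $\A^3$, let $h_\xi$ be the sum of the values of $G_\xi$ at all places, with the same weights as for $h$. The corresponding sum for $\Lambda$ is $1+h$.

\begin{lemme}\label{lem:heights}
The heights $h(q_N)$ are bounded, and $h_{\xi_i^\pm}(p_i(q_N))\to0$. If $\xi_i^\pm=a$ is rational, then $x_a(p_i)$ is not identically $\pm2$ on $V$.
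\end{lemme}
\begin{proof}
Fix $i$, write $q=p_i(q_N)$, and let $\xi$ be one of the $\xi_i^\pm$. There are irrational vectors $\xi_N\to\xi$ such that $G_{\xi_N}(q)=0$ at every place. We claim that $h_\xi(q)\le o(1)(1+h(q))$. For irrational $\xi$, this is Proposition \ref{prop:green}(1).

Let $\xi=a$ be rational, and choose an edge $(a,b)$. After possibly changing the sign of $b$, the vector $\xi_N$ is proportional to $b+sa$, and $k=\lfloor s\rfloor$ tends to infinity with $N$. If $t_a(q)=\pm1$, then $h_a(q)=0$. Otherwise, note that $(y_0,y_1)\neq(0,0)$ at $q$ for large $N$, since $p_i$ is not constant on $V$. So $w=y_1-t^{-1}y_0$ is nonzero for one of the two roots $t$. By \eqref{eq:R}, at every place,
\[
k\log^+|t|\le C\Lambda+\log^+|w^{-1}| .
\]
Summing over the places gives $h_a(q)=2h(t)\le C(1+h(q))/k$. This proves the claim. With Lemma \ref{lem:proper}, it shows that $h(q)$ is bounded. Hence $h_\xi(q)\to0$.

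Suppose that $x_a(p_i)\equiv\pm2$. Then $y_k=(\pm1)^k(y_0+kc)$, where $c=\pm y_1-y_0$ satisfies $c^2=D_i-4$. In particular $c\neq0$ at $q$ for large $N$. By \eqref{eq:R}, the height of $y_k(q)$ is bounded. So the height of the integer $k$ is bounded, which is absurd.
\end{proof}

Let $T$ be the family of functions $x_a(p_i)$, where $a$ runs through the rational vectors among the $\xi_i^\pm$.

\begin{prop}\label{prop:torus}
The closure of $T(V)$ is $\pi(H)$, where $H$ is a torsion coset on which no coordinate is identically $\pm1$.
\end{prop}
\begin{proof}
Let $H$ be a component of $\pi^{-1}(\overline{T(V)})$, and let $\mathcal H$ be the $\Qbar$-Zariski closure of $H\times\{\mathbf s(\mathbf D)\}$ in $\G_m^T\times\G_m^e$. By Lemma \ref{lem:heights}, $\mathcal H$ contains a generic sequence of points whose heights tend to $0$. So it is a torsion coset, by Zhang's theorem \cite[Theorem 6.2]{Zha}. The variety $H$ is a component of a fibre of $\mathcal H\to\G_m^e$, so it is a coset of a subtorus.

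If a character takes a constant value $c$ on $H$, then a power of $c$ is a monomial in the algebraically independent numbers $s_l(\mathbf D)$. The same argument, with $s_l+1$ in place of $s_l$, shows that a power of $c$ is a monomial in the numbers $s_l(\mathbf D)+1$. So $c$ is a root of unity. The last assertion follows from Lemma \ref{lem:heights}.
\end{proof}

\subsection{Balanced subvarieties}
Call \emph{atoms} the elements $x_a(p_i)$ of $T$, and the maps $p_i$ for which at least one of the $\xi_i^\pm$ is irrational. An atom $x_a(p_i)$ carries the Green function $G_a$, and an atom $p_i$ carries the two functions $G_{\xi_i^\pm}$. For a set $B$ of atoms, let $\cV_B$ be the closure of the image of $\cV$ under $(\mathbf D,B)$. Put $\rk(B'/B)=\dim\cV_{B\cup B'}-\dim\cV_B$. This is the relative transcendence degree of $B'$ over $B$ in $\C(V)$. For a set $I$ of Green functions $G_j$, write $\|G_I\|=(\sum_{j\in I}G_j^2)^{1/2}$.

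\begin{prop}\label{prop:balanced}
Let $B\subset B'$ with $r=\rk(B'/B)\ge1$. Some fibre of $\cV_{B'}\to\cV_B$ has an irreducible component $W$ of dimension $r$ with the following properties.
\begin{enumerate}
\item $W$ is contained in no proper subvariety of $\cV_{B'}$ defined over $\Qbar$.
\item As $I$ runs through the sets of Green functions of $B'$, the measures $(dd^c\|G_I\|)^r$ on the smooth locus of $W$ are multiples of a single measure. They are supported where all these Green functions vanish.
\end{enumerate}
\end{prop}
\begin{proof}
Call a function on an affine space \emph{admissible} if, for every $\epsilon>0$, it is within $\epsilon\Lambda$ of a function $\frac1k\log^+\max_j|Q_j|$, over all valued fields. Here the $Q_j$ are finitely many integer polynomials. An admissible function defines a strongly nef adelic divisor in the sense of \cite{YZ}; see also \cite[\S2]{Ab1}. Admissible functions are stable under sums, positive multiples, maxima and such limits. For rational $\xi$, the function $G_\xi$ is admissible because $t_m^k+t_m^{-k}$ is an integer polynomial in $x_m$. By Proposition \ref{prop:green}(1), every $G_\xi$ is admissible. So is $\|G_I\|$, which is a supremum of nonnegative linear combinations.

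Let $S_B$ be the sum of the Green functions of $B$ and of the $\log^+|s_l|$. By Lemma \ref{lem:proper}, $S_B$ dominates a positive multiple of $\log^+\|\cdot\|$ on $\cV_B$, up to constants at finitely many places. So its divisor has positive geometric degree. For $\rho,\rho'>0$, the same holds on $\cV_{B'}$ for
\[
F=\|G_I\|+\rho S_B+\rho'S_{B'} .
\]
By Lemma \ref{lem:heights}, the images of the $q_N$ form a generic sequence whose $F$-heights tend to $0$. The height of $\cV_{B'}$ is nonnegative and at most the essential minimum \cite[Theorem 5.3.3]{YZ}, so it is $0$. The equidistribution theorem \cite[Theorem 5.4.3]{YZ} says that, for a nef adelic divisor of positive geometric degree, the Galois orbits of a generic sequence whose heights tend to the height of the variety converge to the normalised Monge--Amp\`ere measure. We apply it at the given complex embedding. The limit $\mu$ of the Galois orbits does not depend on $F$, and it is supported on $\{S_{B'}=0\}$.

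Put $k=\dim\cV_B$. The measure $(dd^cF)^{k+r}$ is a multiple of $\mu$, and it is a polynomial in $\rho,\rho'$. Taking a coefficient, we see that $(dd^cS_B)^k\wedge(dd^c\|G_I\|)^r$ is a multiple of $\mu$. By the Fubini formula for continuous plurisubharmonic functions, this measure is the integral of the measures $(dd^c\|G_I\|)^r$ on the fibres, against the nonzero measure $(dd^cS_B)^k$ on $\cV_B$. So (2) holds for almost every fibre. These measures do not charge proper subvarieties \cite{BT}, so almost every point of $\cV_B$ is generic over $\Qbar$. Any component of the fibre over such a point satisfies (1).
\end{proof}

On $W$, the parameters are constant and different from $4$. By (1), a relation $p_j=\gamma p_i$ on $W$ holds on $\cV$, hence on $V$.

\begin{prop}\label{prop:curve}
Let $W$ be as in Proposition \ref{prop:balanced}, with $r=1$. Let $G_1=G_\xi(p_i)$ and $G_2=G_{\xi'}(p_j)$ be Green functions of $B'$ that are not constant on $W$. If $\xi$ is irrational, then so is $\xi'$, and $p_j=\gamma p_i$ on $W$ for some $\gamma\in\Gamma$ with $\gamma\xi\in\R\xi'$.
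\end{prop}
\begin{proof}
Work on the normalisation of $W$. The Laplacians of $G_1$ and $G_2$ are nonzero and proportional, so $G_2-cG_1$ is harmonic for some $c>0$. It has logarithmic growth, so $\partial(G_2-cG_1)$ is a logarithmic form. Let $\mathfrak b$ be a point at infinity at which $p_i\to\infty$. Near $\mathfrak b$ we have $G_1>0$, so $G_1$, $G_2$ and $(G_1^2+G_2^2)^{1/2}$ are all harmonic. The Laplacian of the last function is $|G_1\nabla G_2-G_2\nabla G_1|^2(G_1^2+G_2^2)^{-3/2}$. Therefore $G_2=c'G_1$ near $\mathfrak b$, for a constant $c'$.

By Proposition \ref{prop:transc}(1), $c'=c$. If $\xi'$ were rational, $\partial G_1$ would be a multiple of the logarithmic form $d\log t_{\xi'}$ on a cover of the curve. The same proposition excludes this. So $\xi'$ is irrational, and Theorem \ref{thm:local} applies.
\end{proof}

\begin{prop}\label{prop:surface}
Let $W$ be as in Proposition \ref{prop:balanced}, with $B'=B\cup\{p_i,p_j\}$ and $r=2$. Suppose that $p_i$ and $p_j$ are generically finite on $W$, and that the four vectors $\xi_i^\pm,\xi_j^\pm$ are irrational. Then $p_j=\gamma p_i$ on $W$, where $\gamma\in\Gamma$ maps one of the lines $\R\xi_i^\pm$ to one of the lines $\R\xi_j^\pm$.
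\end{prop}
\begin{proof}
Replace $W$ by its normalisation. Let $\xi_1,\xi_2$ be the vectors of $p_i$ and $\xi_3,\xi_4$ those of $p_j$. Let $G=(G_1,\dots,G_4)$ be the corresponding Green functions. The map $G:W\to\R^4$ is proper by Lemma \ref{lem:proper}. We will use twice that a nonempty compact subset of an affine variety cannot contain a germ of holomorphic curve through each of its points. This is seen by maximising the Euclidean norm.

\emph{Step 1: a component at infinity.} On a smooth projective model of $W$, the pullbacks of the hyperplanes at infinity by $p_i$ and $p_j$ are big and nef, so they meet. Blowing up a common point, we get a divisor $F$ along which both maps tend to infinity. Let $o_\infty$ be a general point of $F$. Apply Lemma \ref{lem:branch} and Proposition \ref{prop:green}(2) to the valuation of $F$. In a neighbourhood of $o_\infty$, the complement of $F$ lies in a component $\Omega$ of $\{G_1,\dots,G_4>0\}$, and all the B\"ottcher coordinates are meromorphic. The algebraic curves through $o_\infty$ that are transverse to $F$ fill an open subset of $\Omega$. We call them \emph{test curves}.

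\emph{Step 2: $G(\Omega)$ lies in a real plane $\Sigma$.} Locally on $\Omega$, write $G=\Re L$ with $L$ holomorphic. The forms $\partial G_1$ and $\partial G_2$ are generically independent. Otherwise, in a component of $\{G_1,G_2>0\}\subset\cM_{D_i}$, a level set of $(G_1,G_2)$ would be compact and foliated by holomorphic curves. Likewise $\partial G_3$ and $\partial G_4$ are generically independent.

Work in a small ball, with coordinates $z$, on which $dL$ is injective. The Hessian of the Euclidean norm at $G$ is semipositive, with kernel spanned by $G$. So the equation $(dd^c\|G\|)^2=0$ says that $L(z)+\overline{L(z)}$ lies in the image $E_z$ of $dL_z$. This identity is holomorphic in $z$ and $\bar z$, so $L(z)+\overline{L(z')}\in E_z$ for all $z,z'$ in the ball. Differentiating in $z'$ gives $\overline{E_{z'}}=E_z$. Thus $E_z$ is constant and defined over $\R$. It contains $G(z)$, and the claim follows by analytic continuation. Both $(G_1,G_2)$ and $(G_3,G_4)$ are linear coordinates on $\Sigma$.

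\emph{Step 3: a boundary point.} There is $o\in\partial\Omega$ with $G(o)\neq0$. Otherwise, a level set of the pluriharmonic function $G_1+\dots+G_4$ in $\Omega$ would be compact, and it contains a holomorphic curve through each of its points. By symmetry, we may assume $G_1(o)=0$. Then $G_2(o)>0$.

Suppose that $G_3(o)>0$ and $G_4(o)>0$. On $\Sigma$ we have $G_1=\alpha G_3+\beta G_4$ for some $\alpha,\beta\in\R$. Let $\mathcal L\subset\Q^6$ be the smallest subspace whose real span contains $(\xi_1,-\alpha\xi_3,-\beta\xi_4)$. By Lemma \ref{lem:cartier}, each integer vector of $\mathcal L$ gives a monomial in the B\"ottcher coordinates of $\xi_1,\xi_3,\xi_4$ that is constant on each test curve near $o_\infty$. This monomial is then holomorphic at $o_\infty$, so it is constant on $\Omega$. As $\xi_1$ is irrational, $\mathcal L$ projects onto the first factor $\Q^2$. So on $\Omega$, each $\omega_{\xi_1}(m)$ is a constant linear combination of the forms $\omega_{\xi_3}(m')$ and $\omega_{\xi_4}(m')$. These are holomorphic near $o$. A small holomorphic disc near $o$ that meets both $\Omega$ and $\partial\Omega$ contradicts Corollary \ref{cor:disc}.

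So one of $G_3,G_4$ vanishes at $o$, say $G_3$. Then $G_1$ and $G_3$ are proportional on $\Sigma$. By Theorem \ref{thm:local}, each test curve satisfies a relation $p_j=\gamma p_i$ with $\gamma\xi_1\in\R\xi_3$. There are uncountably many test curves, so one $\gamma$ works on all of $W$.
\end{proof}

\section{Proof of Theorem \ref{thm:A}}\label{sec:proofA}

\subsection{The structure of small subvarieties}
Let $V$ be small for $(\xi_i^\pm)$, and let $V_i$ be the closure of $p_i(V)$. Two indices $i\neq j$ are \emph{linked} if $p_j=\gamma p_i$ on $V$ for some $\gamma\in\Gamma$ that maps one of the lines $\R\xi_i^\pm$ to one of the lines $\R\xi_j^\pm$. Put $r_i=0$ if both $\xi_i^\pm$ are rational, $r_i=1$ if exactly one is rational, and $r_i=\dim V_i$ if both are irrational.

\begin{thm}\label{thm:structure}
Suppose that no $p_i$ is constant and that no two indices are linked. Then
\[
\dim V=\dim\overline{T(V)}+\sum_ir_i .
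\]
If both $\xi_i^\pm$ are irrational and $r_i=1$, then $V_i$ is fixed pointwise by some $\gamma\in\Gamma$ with $\gamma\xi_i^+\in\R\xi_i^-$.
\end{thm}
\begin{proof}
Let $p_i$ be an atom, and let $B$ be a set of atoms with $\rk(p_i/B)=1$. Apply Proposition \ref{prop:curve} to $B'=B\cup\{p_i\}$ and to the two Green functions of $p_i$. We obtain the following.
\begin{enumerate}
\item[(a)] If both $\xi_i^\pm$ are irrational, then $V_i$ is fixed pointwise by some $\gamma$ with $\gamma\xi_i^+\in\R\xi_i^-$. In particular $V_i$ is a curve.
\item[(b)] If $\xi_i^\pm=a$ is rational, then $\rk(x_a(p_i)/B)=0$.
\end{enumerate}
Taking $B=\emptyset$ in (a) proves the last assertion of the theorem. Let $T_i\subset T$ be the set of traces that belong to the index $i$. Then $\rk(p_i/T_i)=r_i$, by (b) with $B=\emptyset$ when $V_i$ is a curve and $T_i\neq\emptyset$. If $r_i=0$, then $p_i$ is algebraic over $T_i$. So it suffices to prove that an atom $p_i$ still has rank $r_i$ over the set of all other atoms.

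Starting from $T_i$, add the other atoms one at a time, those of $T$ first. Suppose that the rank of $p_i$ drops for the first time when the atom $\sigma$ is added to the set $B$. By (a), it cannot drop from $2$ to $1$. So $\rk(p_i/B\cup\{\sigma\})=0$, and by additivity
\[
\rk(\sigma/B)-\rk(\sigma/B\cup\{p_i\})=r_i .
\]
If $\rk(\sigma/B)=2$, then $\sigma=p_j$ for some $j$, and $B\supset T$. So both $\xi_j^\pm$ are irrational and $V_j$ is a surface. By (a), $\rk(\sigma/B\cup\{p_i\})\neq1$. In all cases, therefore, $p_i$ and $\sigma$ have rank $r_i$ over $B$, and each is algebraic over $B$ and the other.

Apply Proposition \ref{prop:balanced} to $B'=B\cup\{p_i,\sigma\}$. If $r_i=1$, Proposition \ref{prop:curve} shows that $\sigma\notin T$, and that $\sigma=p_j$ with $i,j$ linked. If $r_i=2$, Proposition \ref{prop:surface} shows that $i$ and $j$ are linked. Both conclusions contradict the hypothesis.
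\end{proof}

\subsection{From dense periodic points to torsion cosets}
Assume (1) of Theorem \ref{thm:A}. The endpoints of the geodesics that meet $K$ form a compact set of pairs of distinct points. There are only countably many subvarieties defined over $\overline{\Q(\mathbf D)}$. So, by a diagonal argument, $V$ is small for some family $(\xi_i^\pm)$.

A constant coordinate is a point of $\Per_K(D_i)$, and we remove it. If $p_j=\gamma p_i$ with $i\neq j$, we may also remove the index $j$. Indeed, suppose that the projection of $V$ is toric. Then so is $V$: take $(a_j,b_j)=(\gamma a_i,\gamma b_i)$, and add the equations $t_{a_j}=\pm t_{a_i}$ and $t_{b_j}=\pm t_{b_i}$ to those of the coset.

We can now apply Theorem \ref{thm:structure}. Keep the rational vectors among the $\xi_i^\pm$, and complete them to pairs $(a_i,b_i)$ as follows. If $V_i$ is a curve and both $\xi_i^\pm$ are irrational, take $\gamma$ as in the theorem. Choose $a_i$ with $b_i:=\gamma a_i\neq\pm a_i$, so that $x_{b_i}=\pm x_{a_i}$ on $V_i$. In all other cases, choose the missing curves arbitrarily. Let $H'$ be the product of the coset $H$ of Proposition \ref{prop:torus} with one factor for each $i$ such that $r_i>0$. This factor is $\{t_{b_i}=\pm t_{a_i}\}$ in the first case, and $\G_m^{r_i}$ otherwise. Then $\tau(V)\subset\pi(H')$, and $\dim H'=\dim V$ by Theorem \ref{thm:structure}. Since $\tau$ and $\pi$ are finite, $V$ is a component of $\tau^{-1}(\pi(H'))$. No coordinate is identically $\pm1$ on $H'$. So $V$ is special.

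\subsection{The converse}
It suffices to treat a toric variety $V$. The map $\tau$ is finite and surjective, from an irreducible variety to a normal one. So $V$ maps onto $\pi(H)$. The torsion points of $H$ with no coordinate equal to $\pm1$ are dense in $H$, so the points of $V$ above them are dense in $V$. The $i$-th coordinate of such a point is fixed by $T_{a_i}^N$ and $T_{b_i}^N$, for every sufficiently divisible $N$. For large $N$, the automorphism $T_{a_i}^NT_{b_i}^{-N}$ is loxodromic, and its axis is close to the geodesic from $a_i$ to $b_i$. So all these points lie in $\prod_i\Per_K(D_i)$, for one compact set $K$. This proves Theorem \ref{thm:A}.\qed

\begin{rmq}\label{rmq:K}
Let $q\in\cM_0$ be the fibre group of a hyperbolic punctured torus bundle, and let $a$ be a simple closed curve. Then $x_a(q)\notin[-2,2]$. The conic $\{x_a=x_a(q)\}$ contains the infinite orbit $(T_a^kq)$, and each point of this orbit is fixed by a loxodromic automorphism. The conic is not special. Indeed, with the notation of the proof of Lemma \ref{lem:exp}, we have $G_{b+sa}=\log|\theta|+s\log|t_a|+o(1)$ at one of its ends. Since $|t_a|\neq1$, the Green functions of two different slopes are never proportional on it. So the compact set $K$ is needed in Theorem \ref{thm:A}.
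\end{rmq}

\section{For fixed automorphisms}\label{sec:fixed}

\begin{proof}[Proof of Theorem \ref{thm:B}]
The variety $V$ is small for the eigenvectors $\xi_i^\pm$ of the $f_i$. These are irrational, so $T$ is empty. The two eigenlines of $f_i$ are Galois conjugate. So if $\gamma$ maps one eigenline of $f_i$ to an eigenline of $f_j$, it maps the axis of $f_i$ to the axis of $f_j$. Then $\gamma f_i\gamma^{-1}$ and $f_j$ have a common iterate.

Remove the constant coordinates, and keep one index in each class of linked indices. By Theorem \ref{thm:structure}, what remains is the product of the $V_i$. If $V_i$ is a curve, it is fixed pointwise by some $\gamma$ that exchanges the two eigenlines of $f_i$. So $\gamma$ conjugates an iterate of $f_i$ to its inverse. The element $\gamma^2$ fixes both eigenlines. It is not loxodromic, since it fixes a curve, so it is trivial or a sign change. A nontrivial sign change has finitely many fixed points on $\cM_{D_i}$. Hence $\gamma^2$ is the identity.
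\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:C}]
If $\Per(f)\cap\Per(g)$ is Zariski dense, Theorem \ref{thm:B} applies to the diagonal and to $f\times g$. It gives one block with $\gamma_1=\gamma_2$, so $f$ and $g$ have a common iterate. Conversely, the periodic points of a loxodromic automorphism are Zariski dense \cite{Xie1}.

For the second assertion, consider the involutions
\[
\sigma(x,y,z)=(-x,\,y,\,z-xy),\qquad\sigma'(x,y,z)=(-x,\,y-xz,\,z).
\]
Both fix the conic $\{x=0\}$ pointwise. They act on $\HH^2$ as the reflections in two sides of an ideal triangle, so $\sigma\sigma'$ is parabolic. Let $\sigma''$ be a conjugate of $\sigma$ whose line of reflection is at positive distance from that of $\sigma$. Then $f=\sigma\sigma''$ is loxodromic, and $\sigma f\sigma=f^{-1}$. Put $g=\sigma'f\sigma'$. If $f$ and $g$ had a common iterate, then $\sigma'$, and hence $\sigma\sigma'$, would preserve the axis of $f$. This is impossible.

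Let $\cC$ be a component of $\{x=0\}$. If $p\in\cC$ and $x(f^kp)=0$ with $k\geq1$, then $f^kp=\sigma f^kp=f^{-k}p$. So $p\in\Per(f)$. As $\sigma'p=p$, we also have $p\in\Per(g)$. It remains to see that there are infinitely many such points.

If not, the forms $d\log(x\circ f^k)$ on $\cC$ all lie in one finite-dimensional space of logarithmic forms. Let $\lambda$ be the spectral radius of $f$. Near a point at infinity of $\cC$, the functions $\lambda^{-k}\log|x\circ f^k|$ converge locally uniformly to $G_\xi$, for an eigenvector $\xi$ of $f$. So $\partial G_\xi$ is a logarithmic form there, which contradicts Proposition \ref{prop:transc}(1).
\end{proof}

\end{document}
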